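\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Square-root cancellation and uniform bounds for nilflows]{Square-root cancellation and uniform equidistribution for higher step nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
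We prove that almost every orbit of a Diophantine nilflow, on an arbitrary nilmanifold, equidistributes at the rate $T^{-1/2}(\log T)^{1/2+\eps}$. The powers of $T$ and of $\log T$ are both optimal. We also give explicit exponents valid for all orbits. One of them depends only on the step and the Diophantine type. Another is quasi-polynomial in the dimension and the type, and polynomial when the derived length of the group is bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Green and Tao \cite{GT12} showed that every orbit of a Diophantine nilflow equidistributes with a power saving, but did not compute the power. Flaminio and Forni \cite{FF14} found an explicit power for almost every orbit on quasi-Abelian nilmanifolds. Kim \cite{K20} extended their method to $k$-step Lie algebras $\n$ satisfying a transversality condition. For almost every orbit he obtained the rate $T^{-1/(3S_\n(k))+\eps}$, where
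\[
S_\n(k)=(n_1-1)(k-1)+n_2(k-2)+\dots+n_{k-1}
\]
and $n_j$ is the dimension of the $j$-th quotient of the descending central series. He asked for bounds valid at all points and on all nilmanifolds.

For all orbits, explicit exponents are known in particular families: Heisenberg nilflows \cite{FF06}, some flows of step three \cite{F16,K20}, and filiform nilflows \cite{FF23}. In the filiform case the saving is comparable to the one given by Vinogradov's mean value theorem \cite{BDG16}. On a general nilmanifold of dimension $d$, the best result we know is that of Leng \cite{L23}. It applies to all polynomial sequences, with exponents whose reciprocals have size $O_k(d^{O_k(1)})$.

Let $N$ be a connected, simply connected nilpotent Lie group of dimension $d$ and step $k$. Let $\Gamma$ be a lattice, and give $M=\Gamma\backslash N$ its Haar probability measure. For $X\in\n$ we write
\[
\phi^t(x)=x\exp(tX),\qquad \A_Tf(x)=\frac1T\int_0^Tf(\phi^tx)\,dt .
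\]
Let $\bar X\in\R^{n+1}$ be the frequency vector of the projected toral flow. We say that $X$ is \emph{Diophantine of type} $\tau\ge1$ if there is $c>0$ such that
\begin{equation}\label{dio}
|m\cdot\bar X|\ge c|m|^{-\tau}\qquad\text{for all }m\in\Z^{n+1}\setminus\{0\}.
\end{equation}
The condition $D_n(\nu)$ of \cite{FF14,K20} implies \eqref{dio} with $\tau=n\nu$ (Lemma \ref{lem:Dn}). Our first result removes the transversality condition and the restriction $\nu\le k/2$ from Kim's main theorem, and replaces his exponent by $1/2$.

\begin{theorem}\label{thm:ae}
Let $X$ be Diophantine of type $\tau$, and let $s>(d+\tau)/2+1$. For every $\eps>0$ there is $K_\eps\in L^2(M)$ with the following property. For almost every $x\in M$, for every zero-average $f$ in the Sobolev space $W^s(M)$ and for every $T\ge1$,
\[
|\A_Tf(x)|\le K_\eps(x)\,T^{-1/2}(\log 2T)^{1/2+\eps}\,\|f\|_s .
\]
\end{theorem}

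The power of $T$ is optimal for every such flow of step $k\ge2$, even if one only asks, as in \cite{K20}, that $K_\eps\in L^p$ for all $p<2$. The theorem is false with $\eps=0$, already for a Heisenberg nilflow. Both facts are proved in the appendix. For Weyl sums, almost sure square-root bounds are known from the Menshov--Rademacher theorem \cite{CS19}. We use the Carleson--Hunt inequality instead, as Baker \cite{B81} did in the metric theory of discrepancy.

We turn to bounds for all points. Let $\n_j$ be the descending central series and put $\gr_j=\n_j/\n_{j+1}$. The map $\ad_X$ sends $\gr_j$ to $\gr_{j+1}$. We say that the \emph{graded transversality condition} holds if
\begin{equation}\label{trans}
\gr_j=\ad_X(\gr_{j-1})+\ker(\ad_X|_{\gr_j})\qquad\text{for }2\le j\le k .
\end{equation}
This is Kim's condition, imposed on the graded Lie algebra. It holds for Diophantine flows on 2-step, quasi-Abelian and triangular nilmanifolds.

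\begin{theorem}\label{thm:weyl}
Let $k\ge2$ and let $X$ be Diophantine of type $\tau$. Put
\[
\beta=\frac1{2\big((\tau+2)^{k-1}-2^{k-1}\big)}\ \text{ in general},\qquad
\beta=\frac1{(2^k-2)\,\tau}\ \text{ if \eqref{trans} holds}.
\]
For every $\eps>0$ there are $s$ and $C$ such that, for all $x\in M$, all $T\ge1$ and all smooth zero-average $f$,
\[
|\A_Tf(x)|\le C\,T^{-\beta+\eps}\|f\|_{C^s}.
\]
\end{theorem}

Neither exponent involves the dimension of $M$. For fixed $k$, the order $1/\tau$ of the second exponent is optimal (Proposition \ref{prop:heis}). The proof follows the differencing scheme of \cite{GT12}. What we add is a way to carry an integral frequency on the original nilmanifold through the induction, and to show that it does not vanish.

These exponents decay exponentially in $k$, as in Weyl's inequality. The next theorem avoids this on every nilmanifold. Recall that the derived length $\ell$ of $N$ is at most $1+\log_2k$.

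\begin{theorem}\label{thm:derived}
There is an absolute constant $c_0>0$ with the following property. Let $N$ have derived length $\ell$, let $X$ be Diophantine of type $\tau$, and put
\[
\eta=\big(c_0\,(d+\tau)^{-8}\big)^{\ell}.
\]
Then there is $C$ such that, for all $x\in M$, all $T\ge1$ and all zero-average Lipschitz functions $f$,
\[
|\A_Tf(x)|\le C\,T^{-\eta}\|f\|_{\Lip}.
\]
\end{theorem}

Thus $1/\eta\le(d+\tau)^{O(\log 2k)}$ in general. For metabelian groups of any step, $1/\eta$ is bounded by a fixed polynomial in $d+\tau$. The proof uses Theorem \ref{thm:ae} as an input and counts large values through a sequence of scales. This is in the spirit of the Linnik--Karatsuba proof of Vinogradov's theorem. A related iteration, with Gram matrices on $p$-adic fibres, appears in work of Chow and Dietmann \cite{CD26}.

The triangular nilmanifolds are the main example of \cite{K20}. There $\ad_X\colon\gr_{j-1}\to\gr_j$ is onto as soon as no coordinate of $\bar X$ vanishes, so we obtain the following.

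\begin{corollary}
Let $N$ be the group of unipotent upper triangular matrices of size $k+1\ge3$. Let $X$ be of Roth type, that is, Diophantine of every type $\tau>k-1$. Then ergodic averages of smooth zero-average functions are $O(T^{-1/2+\eps})$ at almost every point. They are $O(T^{-\beta+\eps})$ uniformly at all points, where
\[
\beta=\max\Big\{\frac1{(2^k-2)(k-1)},\ k^{-C_0\log k}\Big\}
\]
and $C_0$ is an absolute constant.
\end{corollary}

For $k=3$ this is the uniform exponent $1/12$ of \cite[Theorem 1.3]{K20}. For $k\le7$ it is larger than the exponent $1/(3(k-1)(k^2+k-3))$, which \cite[Corollary 1.2]{K20} gives only almost everywhere.

\medskip
\noindent\textbf{Open problem.} One would like the exponent $1/(3S_\n(k))$ for all points on all nilmanifolds, as conjectured in \cite{K20}, or at least a fixed negative power of $d+\tau$. We do not prove either statement in general. Theorem \ref{thm:weyl} gives the first when \eqref{trans} holds and $(2^k-2)\tau\le3S_\n(k)$. Theorem \ref{thm:derived} gives the second for bounded derived length. For filiform nilflows of large step, our uniform exponents are weaker than those of \cite{BDG16,FF23}.

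\medskip
Section \ref{sec:prelim} fixes notation and draws the consequences of the Diophantine condition. Theorems \ref{thm:ae}, \ref{thm:weyl} and \ref{thm:derived} are proved in Sections \ref{sec:ae}, \ref{sec:weyl} and \ref{sec:derived}. The appendix contains the lower bounds.

\section{Nilflows on higher step nilmanifolds}\label{sec:prelim}

\subsection{Background}
We refer to \cite[Chapter 5]{CG90} for lattices and rational subgroups. We write $e^Y=\exp Y$ for $Y\in\n$, and $\e(t)=e^{2\pi it}$. Constants $c,C$ may depend on $M$, on $X$ and on the orders of the norms used, but never on $x$ or $T$.

If $A$ is a connected rational normal subgroup, $M/A$ denotes the nilmanifold $\Gamma A\backslash N$. The groups $N_j=\exp\n_j$, the terms of the derived series, and commutators of such subgroups are all of this kind. The image of $\log(\Gamma\cap N_j)$ is a lattice in $\gr_j$. A linear form is \emph{integral} if it takes integer values on the relevant lattice. Condition \eqref{dio} concerns integral forms on $\gr_1$, and it passes to every factor $M/A$.

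Fix a basis $Y_1,\dots,Y_d$ of $\n$, viewed as vector fields on $M$. It defines the metric, the $C^s$ norms, the Laplacian $\Delta=-\sum Y_i^2$ and the norms $\|f\|_s=\|(1+\Delta)^{s/2}f\|_{L^2}$. Lipschitz norms include the supremum norm.

For a nonzero integral form $\chi$ on $\gr_j$, let $H_{j,\chi}$ be the space of $f\in L^2(M)$ such that
\[
f(xe^Z)=\e(\chi(Z))f(x)\qquad\text{for all }Z\in\n_j .
\]
Fourier expansion along the torus fibres of $M/N_{j+1}\to M/N_j$ gives the orthogonal decomposition
\begin{equation}\label{decomp}
L^2(M)=\mathbb C\oplus\bigoplus_{j=1}^k\bigoplus_{\chi\ne0}H_{j,\chi}.
\end{equation}
The projections $f\mapsto f_{j,\chi}$ commute with right translations and do not increase the supremum norm. Since $Zf_{j,\chi}=2\pi i\chi(Z)f_{j,\chi}$ for $Z\in\n_j$, we have
\begin{equation}\label{decay}
\|f_{j,\chi}\|_{C^s}\le\|f\|_{C^s},\qquad \|f_{j,\chi}\|_\infty\le C|\chi|^{-s}\|f\|_{C^s}.
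\end{equation}

\subsection{Diophantine estimates}
Let $\|\cdot\|$ denote the distance to the nearest integer. By definition, $\alpha\in D_n(\nu)$ if there is $C(\alpha)$ such that, for all $Q\ge1$ and $\delta>0$,
\[
\#\{r\in\Z: |r|\le Q,\ \max_i\|r\alpha_i\|\le\delta^{1/n}\}\le C(\alpha)\max\{Q^{1-1/\nu},Q\delta\}.
\]

\begin{lemma}\label{lem:Dn}
If $\alpha\in D_n(\nu)$, then $\bar X=(1,\alpha)$ satisfies \eqref{dio} with $\tau=n\nu$.
\end{lemma}

\begin{proof}
Let $m\in\Z^n\setminus\{0\}$ have supremum norm $|m|$. Let $\theta>0$ be small and put $\rho=\theta/|m|$. Suppose that $Q\ge1$ is an integer with $Q\|m\cdot\alpha\|\le\theta$. The points $r\alpha$, $0\le r\le Q$, then lie in $\{x\in\T^n:\|m\cdot x\|\le\theta\}$.

Divide $\T^n$ into equal cubes of side between $\rho/2$ and $\rho$. The cubes meeting this set lie in $\{\|m\cdot x\|\le(n+1)\theta\}$, so there are at most $C_n\theta\rho^{-n}$ of them. Taking differences in the most visited cube, we find at least $Q\rho^n/(C_n\theta)$ integers $0\le r\le Q$ with $\max_i\|r\alpha_i\|\le\rho$.

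Fix $\theta$ with $C_n\theta C(\alpha)<1$. The definition, with $\delta=\rho^n$, now forces $Q\rho^n\le Q^{1-1/\nu}$, that is, $Q\le\rho^{-n\nu}$. Hence $\|m\cdot\alpha\|\ge c|m|^{-n\nu}$.
\end{proof}

From now on $X$ is Diophantine of type $\tau$.

\begin{lemma}\label{lem:bracket}
Let $j\ge2$ and let $\chi$ be a nonzero integral form on $\gr_j$. Then $\chi\circ\ad_X$ has norm at least $c|\chi|^{-\tau}$ on $\gr_{j-1}$. If \eqref{trans} holds, then $\chi\circ\ad_X^{j-1}$ has norm at least $c|\chi|^{-\tau}$ on $\gr_1$.
\end{lemma}

\begin{proof}
The pairing $(v,Y)\mapsto\chi([v,Y])$ on $\gr_1\times\gr_{j-1}$ is nonzero, because brackets span $\gr_j$. It is integral on the lattices, because it is induced by group commutators. So for some $Y$ in a fixed basis of the lattice of $\gr_{j-1}$, the form $m=\chi([\,\cdot\,,Y])$ is integral and nonzero, with $|m|\le C|\chi|$. Apply \eqref{dio} to $m$.

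Under \eqref{trans} we have $\ad_X\gr_i=\ad_X^2\gr_{i-1}$ for $i\ge2$. Hence $\ad_X\gr_{j-1}=\ad_X^{j-1}\gr_1$, and the norms of the two forms are comparable.
\end{proof}

\section{Bounds on ergodic averages for almost all points}\label{sec:ae}

Write $I_Tf=T\A_Tf$ and $I_T^*f=\sup_{0\le u\le T}|I_uf|$. We use the Carleson--Hunt theorem \cite[Chapter 6]{G14} in the following form: the operator
\[
\mathcal Cg(\omega)=\sup_{u\ge0}\Big|\int_0^ug(t)\e(-t\omega)\,dt\Big|
\]
is bounded on $L^2(\R)$.

\subsection{A maximal inequality}
Let $j\ge2$, $f\in H_{j,\chi}$ and $Y\in\n_{j-1}$, and put $\kappa=\chi([X,Y])$. We have $e^{-t\ad_X}Y\equiv Y-t[X,Y]$ modulo $\n_{j+1}$, and $[X,Y]$ is central modulo $\n_{j+1}$. Therefore
\begin{equation}\label{twist}
f(xe^{\theta Y}e^{tX})=\e(-\theta t\kappa)\,f(xe^{tX}e^{\theta Y}).
\end{equation}
This relation underlies the classical proof that nilflows have Lebesgue spectrum off the toral factor; see \cite{AGH63,FF07}.

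\begin{lemma}\label{lem:max}
For $1\le j\le k$, smooth $f\in H_{j,\chi}$ and $T>0$,
\[
\|I_T^*f\|_{L^2(M)}\le C\,T^{1/2}|\chi|^{\tau/2}\|f\|_1 .
\]
\end{lemma}

\begin{proof}
If $j=1$, then $|f|$ is constant and $|I_uf|\le|f|\min\{u,|\chi(\bar X)|^{-1}\}$. The claim follows from \eqref{dio}.

Let $j\ge2$. By Lemma \ref{lem:bracket} there is a unit vector $Y\in\n_{j-1}$ with $|\kappa|\ge c|\chi|^{-\tau}$. Define
\[
g_x(t)=1_{[0,T]}(t)f(xe^{tX}),\qquad g_{x,r}(t)=1_{[0,T]}(t)(Yf)(xe^{tX}e^{rY}).
\]
For $t\in[0,T]$ we have $f(xe^{tX}e^{\theta Y})=g_x(t)+\int_0^\theta g_{x,r}(t)\,dr$. By \eqref{twist}, for $0\le\theta\le1$,
\[
I_T^*f(xe^{\theta Y})\le\mathcal Cg_x(\theta\kappa)+\int_0^1\mathcal Cg_{x,r}(\theta\kappa)\,dr .
\]
Take the $L^2$ norm in $\theta$, change variables and apply the Carleson--Hunt theorem. This gives
\[
\int_0^1|I_T^*f(xe^{\theta Y})|^2d\theta\le\frac C{|\kappa|}\Big(\|g_x\|_{L^2}^2+\int_0^1\|g_{x,r}\|_{L^2}^2\,dr\Big).
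\]
Now integrate over $x$. By invariance of Haar measure, the left side becomes $\|I_T^*f\|_{L^2}^2$, and the bracket becomes $T(\|f\|_{L^2}^2+\|Yf\|_{L^2}^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ae}}
The decomposition \eqref{decomp} is invariant under $\Delta$. So the zero-average functions have an orthonormal basis $(f_i)$ with $\Delta f_i=\lambda_if_i$ and with each $f_i$ in some $H_{j,\chi}$. For such $f_i$ we have $|\chi|\le C\lambda_i^{1/2}$, and Lemma \ref{lem:max} gives
\[
\|I_T^*f_i\|_{L^2}^2\le CT(1+\lambda_i)^{1+\tau/2}.
\]
Put $\mathcal D_T^2=\sum_i(1+\lambda_i)^{-s}|I_T^*f_i|^2$. Since $s-1-\tau/2>d/2$, Weyl's law gives $\int_M\mathcal D_T^2\le CT$.

The eigenfunction expansion of a zero-average $f\in W^s(M)$ converges uniformly. By the Cauchy--Schwarz inequality, $I_T^*f(x)\le\mathcal D_T(x)\|f\|_s$ for every $x$. The function
\[
K^2=\sum_{m\ge0}2^{-m}(m+1)^{-1-2\eps}\,\mathcal D_{2^{m+1}}^2
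\]
is integrable. For $2^m\le T<2^{m+1}$ we obtain
\[
|I_Tf(x)|\le K(x)\,2^{m/2}(m+1)^{1/2+\eps}\|f\|_s .
\]
So we may take $K_\eps=CK$. \qed

\section{Uniform bounds by differencing}\label{sec:weyl}

\subsection{The differenced nilmanifold}
A \emph{filtered nilmanifold of length $r$} is a nilmanifold $\Lambda\backslash G$ with connected rational subgroups $G=G_1\supset\dots\supset G_{r+1}=\{1\}$ such that $[G_i,G_j]\subset G_{i+j}$. We write $\gr_i\g=\g_i/\g_{i+1}$. A function $F$ has \emph{frequency} $\chi\in\g_r^*$ if $F(xe^z)=\e(\chi(z))F(x)$ for all $z\in\g_r$. Every smooth function is a sum of components with integral frequencies, and these components satisfy the bounds \eqref{decay}.

Let $r\ge2$. Following \cite[Section 7]{GT12}, put
\[
\g_i^\square=\{(v,w)\in\g_i\times\g_i: v-w\in\g_{i+1}\}.
\]
These are rational subalgebras of $\g\times\g$. The identity $[v,v']-[w,w']=[v-w,v']+[w,v'-w']$ shows that they form a filtration. The last term $\g_r^\square$ is the diagonal of $\g_r\times\g_r$. Let $G'=G_1^\square/G_r^\square$, and let $\Lambda'$ be the image of $(\Lambda\times\Lambda)\cap G_1^\square$. Then $\Lambda'\backslash G'$ is a filtered nilmanifold of length $r-1$. For $i\le r-1$, the map $(v,w)\mapsto(w,v-w)$ identifies $\gr_i\g'$ with $\gr_i\g\oplus\gr_{i+1}\g$.

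\begin{lemma}\label{lem:diff}
Let $V$ lie in a fixed bounded subset of $\g$, let $F$ be smooth with frequency $\chi$, and let $h\ge1$. There are a function $F'$ on $\Lambda'\backslash G'$ and a homomorphism $\iota\colon G\to G'$, preserving filtrations and sending $\Lambda$ into $\Lambda'$, such that the following hold uniformly in $h$. We also write $\iota$ for the map of Lie algebras.
\begin{enumerate}
\item The vector $V'=\iota V$ is bounded, $\|F'\|_{C^s}\le C\|F\|_{C^s}^2$, and
\[
F(\Lambda e^{(t+h)V})\overline{F(\Lambda e^{tV})}=F'(\Lambda'e^{tV'})\qquad\text{for all }t.
\]
\item The induced maps $\gr_i\g\to\gr_i\g'$ have norm at most $Ch$.
\item If $F'$ has a nonzero component of frequency $\chi'$, then on $\gr_{r-1}\g$,
\[
\chi'\circ\iota=-h\,\chi\circ\ad_V+O(|\chi|+|\chi'|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e^{hV}=\gamma g$, with $\gamma\in\Lambda$ and $g$ in a fixed compact set. Define
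\[
\iota(u)=(\gamma^{-1}u\gamma,u),\qquad F'(u_1,u_2)=F(\Lambda u_1g)\overline{F(\Lambda u_2)} .
\]
The function $F'$ is invariant under $G_r^\square$, and it has the stated $C^s$ bound because $g$ is bounded. Since $\Ad(\gamma^{-1})V=\Ad(g)V$, the vector $V'=(\Ad(g)V,V)$ is bounded. Also $\Lambda e^{(t+h)V}=\Lambda ge^{tV}=\Lambda e^{t\Ad(g)V}g$. This proves (1).

We have $\log\gamma\equiv hV-\log g$ modulo $\g_2$. Hence for $v\in\g_i$,
\[
\iota v=(v,v)+(z,0),\qquad z\equiv-[hV-\log g,v]\pmod{\g_{i+2}}.
\]
This proves (2). If $i=r-1$, then $z\in\g_r$. Translation by $(e^z,1)$ multiplies $F'$, and so each of its components, by $\e(\chi(z))$. Thus $\chi'(z,0)=\chi(z)$ for all $z\in\g_r$, and (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}
Define $p_0=0$, and
\[
p_{i+1}=(\tau+2)p_i+2^{i+1}\ \text{ in general},\qquad p_{i+1}=p_i+2^{i+1}\ \text{ under \eqref{trans}}.
\]
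The solutions are $p_i=2((\tau+2)^i-2^i)/\tau$ and $p_i=2^{i+1}-2$. In both cases $\beta=1/(\tau p_{k-1})$ and $p_{k-1}\ge2^{k-1}$.

Let $0<\eps<\beta$. Choose $\sigma>0$ small in terms of $\eps,d,\tau$, and then $s$ large in terms of $\sigma$. We write $a\lessapprox b$ if $a\le CT^{C'\sigma}b$, where $C'$ depends only on $d$ and $\tau$.

\smallskip
\emph{Step 1: reductions.} Let $\|f\|_{C^s}\le1$. It suffices to prove that
\begin{equation}\label{smooth}
\Big|\frac1T\int w(t/T)f(\phi^tx)\,dt\Big|\le\delta:=T^{-\beta+\eps}
\end{equation}
for all large $T$, all $x$, and all smooth $w$ supported in $[0,1]$ with $\|w\|_{C^s}\le1$. Indeed, a smooth dyadic partition of unity writes $1_{(0,T)}$ as a sum of bounded multiples of such weights, translated and rescaled to lengths comparable to $2^{-|i|}T$, $i\in\Z$. The resulting bounds form a geometric series.

Suppose that \eqref{smooth} fails. By \eqref{decay}, the frequencies with $|\chi|>T^\sigma$ contribute $O(T^{-2})$. So some component $f_{r,\chi}$ with $|\chi|\le T^\sigma$ has weighted average $\gtrapprox\delta$. If $r=1$, this average is $O(1/(T|\chi(\bar X)|))$, which contradicts \eqref{dio}. Thus $2\le r\le k$.

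Write $x=\Gamma g_0$ with $g_0$ bounded. Let $\Lambda^0\backslash G^0=M/N_{r+1}$, filtered by the descending central series, and put
\[
V_0=\Ad(g_0)X,\qquad F_0(y)=f_{r,\chi}(yg_0),\qquad \chi_0=\chi,\qquad w_0=w .
\]
Then $f_{r,\chi}(\phi^tx)=F_0(\Lambda^0e^{tV_0})$, and $V_0\equiv X$ modulo $\n_2$.

\smallskip
\emph{Step 2: differencing.} Let $\Lambda^{i+1}\backslash G^{i+1}$ be the differenced nilmanifold of $\Lambda^i\backslash G^i$. These nilmanifolds do not depend on $x$, $f$ or $T$. For $i\le r-1$ we construct a bounded vector $V_i$, a weight $w_i$ and a function $F_i$ of frequency $\chi_i$. The functions $w_i$ and $F_i$ will be bounded in $C^s$, and
\[
|\chi_i|\le T^\sigma,\qquad
\delta_i:=\Big|\frac1T\int w_i(t/T)F_i(\Lambda^ie^{tV_i})\,dt\Big|\gtrapprox\delta^{2^i}.
\]
In particular $\delta_i\ge T^{-1}$. We also choose shifts $h_1,\dots,h_i\ge1$ whose product $\Pi_i$ satisfies $\Pi_i\lessapprox\delta^{-p_i}$, with $\Pi_0=1$.

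Suppose that stage $i\le r-2$ is complete, and let $q(t)$ be the integrand in $\delta_i$. Put
\[
b=T^{(\tau+2)\sigma}\Pi_i^{\tau+1}\ \text{ in general},\qquad b=T^{(\tau+2)\sigma}\ \text{ under \eqref{trans}},
\]
and let $H=Cb\delta_i^{-2}$ with $C$ large. Then $\Pi_iH\lessapprox\delta^{-p_{i+1}}\le T^{1-\eps}$, so $H\le T$. Van der Corput's inequality gives
\[
\delta_i^2\le\frac4H\int_0^H\Big|\frac1T\int q(t+h)\overline{q(t)}\,dt\Big|\,dh .
\]
The range $h\le b$ contributes at most $\delta_i^2/2$. Hence the inner average has modulus at least $\delta_i^2/8$ for some $h=h_{i+1}\in[b,H]$.

Apply Lemma \ref{lem:diff} with this $h$, obtaining $\iota_{i+1}$, $V_{i+1}=\iota_{i+1}V_i$ and $F'$. Put $w_{i+1}(t)=w_i(t+h/T)\overline{w_i(t)}$. As in Step 1, some component $F_{i+1}$ of $F'$, of frequency $|\chi_{i+1}|\le T^\sigma$, has weighted average $\gtrapprox\delta_i^2$. This completes stage $i+1$.

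\smallskip
\emph{Step 3: the integral frequency.} Put $J_i=\iota_i\circ\dots\circ\iota_1$ and $\Xi_i=\chi_i\circ J_i$. Since $J_i$ preserves lattices and filtrations, $\Xi_i$ is an integral form on $\gr_{r-i}$. By Lemma \ref{lem:diff}(2), $J_i$ has norm $O(\Pi_i)$ on the graded pieces. So $|\Xi_i|\le CT^\sigma\Pi_i$. Moreover $\ad_{V_i}\circ J_i=J_i\circ\ad_{V_0}$. Lemma \ref{lem:diff}(3) therefore gives
\begin{equation}\label{rec}
\Xi_{i+1}=-h_{i+1}\,\Xi_i\circ\ad_X+O(T^\sigma\Pi_i).
\end{equation}

We claim that $\Xi_{r-1}\ne0$. In the general case, suppose that $\Xi_i\ne0$, as is true for $i=0$. By Lemma \ref{lem:bracket}, the main term of \eqref{rec} has norm at least
\[
cb\,(T^\sigma\Pi_i)^{-\tau}=cT^{2\sigma}\Pi_i .
\]
This exceeds the error for large $T$, so $\Xi_{i+1}\ne0$. Under \eqref{trans}, we iterate \eqref{rec} and use $h_i\ge T^{(\tau+2)\sigma}$ to get
\[
\Pi_{r-1}^{-1}\,\Xi_{r-1}=\pm\chi\circ\ad_X^{r-1}+O(T^{-(\tau+1)\sigma}).
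\]
By Lemma \ref{lem:bracket} the main term has norm at least $cT^{-\tau\sigma}$. The claim follows in both cases.

\smallskip
\emph{Step 4: conclusion.} The group $G^{r-1}$ is Abelian, so $F_{r-1}$ is a bounded multiple of a character. Along the orbit it is a bounded multiple of $\e(t\,\Xi_{r-1}(\bar X))$. Integration by parts gives
\[
T^{-1}\le\delta_{r-1}\le C\,|T\,\Xi_{r-1}(\bar X)|^{-s}.
\]
Thus $|\Xi_{r-1}(\bar X)|\lessapprox T^{-1}$. Since $\Xi_{r-1}$ is integral and nonzero, \eqref{dio} yields
\[
T\lessapprox|\Xi_{r-1}|^\tau\lessapprox\delta^{-\tau p_{r-1}}\le T^{1-\eps}.
\]
This is impossible when $\sigma$ is small and $T$ is large. \qed

\section{Uniform bounds by induction on the derived length}\label{sec:derived}

In this section $D=d+\tau$ and $s=\lceil D\rceil+3$. We use the inequalities $k\le d\le D$ and $s\le3D$ freely. The constants $c_1,c_2$ and the implied constants in exponents are absolute. Each statement below applies, with the same $D$, to any factor of $M$ in place of $M$.

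By Theorem \ref{thm:ae}, every factor carries an integrable function $K$, with values in $[0,\infty]$, such that
\begin{equation}\label{K}
\Big|\A_Lg(y)-\int g\Big|\le K(y)L^{-1/3}\|g\|_{C^s}
\end{equation}
for all $y$, all smooth $g$ and all $L\ge1$.

\begin{definition}
A factor has \emph{rate} $\eta\in(0,1]$ if $|\A_Tf(x)-\int f|\le CT^{-\eta}\|f\|_{\Lip}$ for all $x$, all Lipschitz $f$ and all $T\ge1$.
\end{definition}

We record two elementary facts. First, a uniform bound $CT^{-\beta}\|f\|_{C^s}$ implies the rate $\beta/s$, by mollifying at scale $T^{-\beta/s}$. Second, $\|\A_Lf\|_{\Lip}\le CL^k\|f\|_{\Lip}$ for $L\ge1$. Right translations permute the fibres of $M\to M/A$, so taking the maximum over each fibre preserves such a Lipschitz bound.

\subsection{Central extensions}

\begin{lemma}\label{lem:central}
Let $Z$ be a connected rational central subgroup. If $M/Z$ has rate $\eta$, then $M$ has rate $\eta/(6ks)$.
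\end{lemma}

\begin{proof}
Let $f$ have zero average and $\|f\|_{C^s}\le1$. Put $\Phi^*(y)=\max_{z\in Z}|\A_Lf(yz)|$. This is a function on $M/Z$ of Lipschitz norm at most $CL^k$. The functions $f(\,\cdot\,z)$ all have the same $C^s$ norm, so \eqref{K} gives $\Phi^*\le KL^{-1/3}$. Hence
\[
|\A_Tf(x)|\le\A_T\Phi^*(x)+2L/T\le C\big(L^{-1/3}+L^kT^{-\eta}+L/T\big).
\]
Take $L=T^{\eta/(2k)}$ and mollify.
\end{proof}

\subsection{Large values on Abelian fibres}
Let $A=\exp\fa$ be a connected rational Abelian normal subgroup. Put $\fa_0=\fa$, $\fa_{i+1}=[\n,\fa_i]$, $A_1=\exp\fa_1$ and $B=M/A$. The group $N/A$ acts on $\fa$ by $\Ad$.

Fix an open ball $U\subset N/A$, in exponential coordinates, which projects injectively to $B$. If a point $y$ of $B$ or of $M$ lies over the image of $U$, let $u(y)\in U$ be its lift. Fix $\psi\in C_c^\infty(U)$ with $0\le\psi\le1$, and regard it also as a function on $B$ and on $M$.

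\begin{definition}
Let $\xi$ be an integral form on $\fa$ which does not vanish on $\fa_1$. A function $F$ on $M$ is \emph{elementary with frequency $\xi$} if $\|F\|_{\Lip}\le1$, $|F|\le\psi$, and
\[
F(ye^a)=\e\big(\xi(\Ad(u(y))a)\big)F(y)
\]
for all $a\in\fa$ and all $y$ over $U$.
\end{definition}

We use the following form of van der Corput's lemma \cite[Proposition 2.1]{SW01}. Let $P$ be a real polynomial of degree at most $k$, let $\Omega$ be a bounded convex set, and let $\varphi$ be a $C^1$ function on a ball containing $\Omega$. Then
\begin{equation}\label{vdc}
\Big|\int_\Omega\e(P)\varphi\Big|\le C\|P\|^{-1/k}\|\varphi\|_{C^1},
\end{equation}
where $\|P\|$ is the sum of the absolute values of the nonconstant coefficients of $P$.

Put
\[
p=6(8ks+5),\qquad m=(pk+2)d+3k+\lceil\tau\rceil+2 .
\]
Thus $p=O(D^2)$ and $m=O(D^4)$. The next lemma is the main estimate of this section.

\begin{lemma}\label{lem:large}
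Let $\eps>0$ be sufficiently small, and put $L_i=\eps^{-p-4i}$. Let $F$ be elementary with frequency $|\xi|\le1/\eps$. Then the projection to $M/A_1$ of the compact set
\[
E=\{y\in M:|\A_{L_i}F(y)|\ge\eps\text{ for all }1\le i\le m\}
\]
has measure at most $\eps$.
\end{lemma}

\begin{proof}
For $a\in\fa$ define
\[
P_a(u,t)=\xi\big(\Ad(u)e^{-t\ad_X}a\big).
\]
This is linear in $a$, and a polynomial of degree at most $k$ in $(\log u,t)$. If $y$ lies over $b\in B$, then
\begin{equation}\label{phase}
F(\phi^t(ye^a))=\e\big(P_a(u(\phi^tb),t)\big)F(\phi^ty)
\end{equation}
whenever $\phi^tb$ lies over $U$; otherwise $F$ vanishes at both points. Let $\|a\|_L$ be the oscillation of $P_a$ on $U\times[0,L]$. It is a seminorm on $\fa$. Put $R_0=\eps^{-3k}$ and $R_1=\eps^{-8k}$.

Call $b\in B$ \emph{good} if $\A_{L_i}K(b)\le\eps^{-2}$ for $1\le i\le m$, where $K$ is the function in \eqref{K} for $B$. By Markov's inequality, the points that are not good have measure at most $m\eps^2\int K\le\eps/2$. Fix a good point $b$ and a point $y$ over it.

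\smallskip
\emph{Step 1: decorrelation.} Let $L=L_i$ with $1\le i\le m$, and suppose that $R_0\le\|a\|_L\le R_1$. Define $g_t=\psi\cdot\e(P_a(u(\cdot),t))$ on $B$. We claim that
\begin{equation}\label{decor}
\Big|\frac1L\int_0^Lg_t(\phi^tb)\,dt\Big|\le\frac{\eps^2}2 .
\end{equation}
All norms on polynomials of bounded degree are equivalent. So for $0\le t\le L$ and $0\le r\le L^{1/2}$,
\[
\|g_t\|_{C^s}\le CR_1^s,\qquad\|g_{t+r}-g_t\|_\infty\le CR_1L^{-1/2}.
\]
Replace $t$ by $t+r$ in \eqref{decor}, and average over $r\in[0,L^{1/2}]$. Up to an error $O(R_1L^{-1/2})$, the average in \eqref{decor} becomes $L^{-1}\int_0^L\A_{L^{1/2}}g_t(\phi^tb)\,dt$. By \eqref{K}, this equals
\[
\frac1L\int_0^L\Big(\int_Bg_t\Big)dt+O\big(R_1^sL^{-1/6}\A_LK(b)\big).
\]
Both errors are $O(\eps^3)$, because $b$ is good and $L\ge\eps^{-p}$. By \eqref{vdc}, in the variables $(\log u,t/L)$, the main term is $O(R_0^{-1/k})=O(\eps^3)$. This proves \eqref{decor}.

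\smallskip
\emph{Step 2: one scale.} Let $L$ be as in Step 1. Suppose that $ye^{a_1},\dots,ye^{a_J}\in E$, and that $R_0\le\|a_j-a_{j'}\|_L\le R_1$ for $j\ne j'$. Choose $|\zeta_j|=1$ with $\zeta_j\A_LF(ye^{a_j})\ge\eps$. Sum over $j$ and use \eqref{phase}, the Cauchy--Schwarz inequality and $|F|^2\le\psi$. With \eqref{decor}, this gives
\[
J^2\eps^2\le\frac1L\int_0^L\psi(\phi^tb)\Big|\sum_j\zeta_j\e\big(P_{a_j}(u(\phi^tb),t)\big)\Big|^2dt\le J+\frac{J^2\eps^2}2 .
\]
Hence $J\le2\eps^{-2}\le\eps^{-3}$.

\smallskip
\emph{Step 3: all scales.} There is a fixed ball $\mathcal B\subset\fa$, independent of $y$, such that $ye^{\mathcal B}$ is the whole fibre over $b$. Let $E_y=\{a\in\mathcal B:ye^a\in E\}$. Let $\mathcal N_i$ be the least number of sets of $\|\cdot\|_{L_i}$-diameter at most $2R_0$ that cover $E_y$. Since $\|a\|_{L_0}\le C|\xi|L_0^k|a|$, we have $\mathcal N_0\le\eps^{-(pk+2)d}$.

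As $P_a$ has degree at most $k$ in $t$, we have $\|a\|_{L_i}\le C\eps^{-4k}\|a\|_{L_{i-1}}$. So each set of the cover at stage $i-1$ has $\|\cdot\|_{L_i}$-diameter at most $R_1$. In its intersection with $E_y$, take a maximal subset that is $R_0$-separated for $\|\cdot\|_{L_i}$. By Step 2 this subset has at most $\eps^{-3}$ points. Therefore $\mathcal N_i\le\eps^{-3}\mathcal N_{i-1}$, and
\begin{equation}\label{cover}
\mathcal N_m\le\eps^{-(pk+2)d-3m}.
\end{equation}

\smallskip
\emph{Step 4: projection.} Let $q\ge1$ be the largest index with $\xi|_{\fa_q}\ne0$. The multilinear form
\[
(W_1,\dots,W_q,a)\mapsto\xi(\ad_{W_1}\cdots\ad_{W_q}a)
\]
is nonzero and rational. It depends only on the classes of the $W_i$ in $\gr_1$ and of $a$ in $\fa/\fa_1$. Choose $W_1,\dots,W_{q-1}$ and $a$ from fixed rational bases so that the resulting form in $W_q$ is nonzero. This form has bounded denominators and size $O(|\xi|)$. By \eqref{dio}, the linear form
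\[
\lambda(a)=\xi(\ad_{W_1}\cdots\ad_{W_{q-1}}\ad_Xa)
\]
on $\fa/\fa_1$ has norm at least $c|\xi|^{-\tau}\ge c\eps^\tau$.

On the other hand, $\partial_tP_a(u,0)=-\xi(\Ad(u)[X,a])$ is $O(\|a\|_L/L)$ on $U$. It is a polynomial of bounded degree in $\log u$, so its derivatives at the identity satisfy the same bound. In particular $|\lambda(a)|\le C\|a\|_L/L$.

Each set of the last cover therefore projects into a slab in $\fa/\fa_1$ of width at most $CR_0\eps^{-\tau}/L_m$. By \eqref{cover} and the choice of $m$, the projection of $E_y$ has Lebesgue measure at most
\[
C\eps^{\,m+p-(pk+2)d-3k-\tau}\le C\eps^2 .
\]
The group $N$ acts trivially on $\fa/\fa_1$. So the fibres of $M/A_1\to B$ are copies of one fixed torus with universal cover $\fa/\fa_1$. Over each good point, the projection of $E$ thus has fibre measure at most $C\eps^2\le\eps/2$. Fubini's theorem completes the proof.
\end{proof}

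\subsection{Abelian extensions}

\begin{proposition}\label{prop:abelian}
If $M/A_1$ has rate $\eta$, then $M$ has rate $c_1\eta/D^6$.
\end{proposition}

\begin{proof}
We first show that every elementary function $F$ of frequency $\xi$ satisfies
\begin{equation}\label{elem}
|\A_TF(x)|\le C|\xi|T^{-\eta'},\qquad\eta'=c_2\eta/D^5 .
\end{equation}
After multiplying $F$ by a constant of modulus one, we may assume that $\A_TF(x)>0$. Put $\delta=c\,\A_TF(x)/|\xi|$ with $c$ small, and $\eps=\delta^2/4$. Then $\A_TF(x)\ge4\delta$, and Lemma \ref{lem:large} applies. Since $L_m^k=\delta^{-O(D^5)}$, the bound \eqref{elem} will follow from
\begin{equation}\label{goal}
T^\eta\le C\delta^{-2}L_m^k .
\end{equation}
This is clear if $L_m>\delta T$, so assume that $L_m\le\delta T$.

Put $\Phi=\min_{1\le i\le m}|\A_{L_i}F|$. We show that $\A_T\Phi(x)\ge\delta^2$, by the stopping time argument familiar from the maximal ergodic theorem and Pliss's lemma. Start at $t=0$, and repeat the following while $t\le T-L_m$. If $\operatorname{Re}\A_{L_i}F(\phi^tx)<\delta$ for some $i$, move to $t+L_i$. Otherwise mark the interval $[t,t+1]$ and move to $t+1$. If $\mathcal M$ intervals are marked, then
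\[
4\delta T\le\operatorname{Re}\int_0^TF(\phi^tx)\,dt\le\delta T+\mathcal M+L_m ,
\]
so $\mathcal M\ge2\delta T$. On each marked interval, $\Phi(\phi^tx)\ge\delta-2/L_1\ge\delta/2$. Hence $\A_T\Phi(x)\ge\delta^2$.

Let $\Phi^*$ be the maximum of $\Phi$ over the fibres of $M\to M/A_1$. Its Lipschitz norm is at most $CL_m^k$. By Lemma \ref{lem:large}, $\int\Phi^*\le2\eps=\delta^2/2$. The hypothesis on $M/A_1$ now gives
\[
\delta^2\le\A_T\Phi^*(x)\le\delta^2/2+CL_m^kT^{-\eta},
\]
which is \eqref{goal}.

Now let $\|f\|_{C^s}\le1$. Take a finite smooth partition of unity $(\psi_U)$ on $B$, subordinate to balls $U$ as above. For $gA\in U$ and $\xi$ integral, put
\[
f_{U,\xi}(\Gamma g)=\psi_U(gA)\int_{\fa/\log(\Gamma\cap A)}f(\Gamma e^ag)\,\e(-\xi(a))\,da ,
\]
and extend this function by zero. Then $f=\sum_{U,\xi}f_{U,\xi}$.

The terms with $\xi|_{\fa_1}=0$ add up to the average of $f$ over the fibres of $M\to M/A_1$. This function has the same mean as $f$, and the hypothesis applies to it. Integration by parts shows that each other term is $O(|\xi|^{1-s})$ times an elementary function of frequency $\xi$. Since $s\ge d+3$, we can sum \eqref{elem} over $\xi$. We obtain $|\A_Tf(x)-\int f|\le CT^{-\eta'}$, and mollification finishes the proof.
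\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derived}]
Let $N=N^{(0)}\supset\dots\supset N^{(\ell)}=\{1\}$ be the derived series. The one-point factor $M/N^{(0)}$ has rate $1$. Suppose that $M/N^{(i)}$ has rate $\eta_i$.

Work in the group $N/N^{(i+1)}$, with the Abelian normal subgroup $A=N^{(i)}/N^{(i+1)}$. The subgroup $A/A_1$ is central in the quotient by $A_1$. By Lemma \ref{lem:central}, the corresponding factor has rate $\eta_i/(6ks)\ge\eta_i/(18D^2)$. By Proposition \ref{prop:abelian}, $M/N^{(i+1)}$ has rate $c_0\eta_i/D^8$ with $c_0=c_1/18$. The theorem follows after $\ell$ steps.
\end{proof}

\appendix
\section{Optimality of the exponents}

\subsection{The power of $T$}

\begin{proposition}
Let $k\ge2$ and let $X$ be Diophantine. There is a smooth zero-average $f$ such that $T^{-1}\|I_Tf\|_{L^2}^2$ has a positive limit. For this $f$ and any $\eps>0$, no function $K\in\bigcap_{p<2}L^p(M)$ satisfies $|\A_Tf|\le KT^{-1/2-\eps}$ almost everywhere for all $T\ge1$.
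\end{proposition}

\begin{proof}
Take a smooth nonzero $f_0$ in some $H_{2,\chi}$, and $Y$ with $\kappa=\chi([X,Y])\ne0$. Put $f_\theta(x)=f_0(xe^{\theta Y})$ and $\rho_\theta(t)=\langle f_\theta\circ\phi^t,f_\theta\rangle$. By \eqref{twist},
\[
\rho_\theta(t)=\e(\theta t\kappa)\rho_0(t).
\]
Differentiating twice in $\theta$ shows that $\rho_0(t)=O(t^{-2})$. So $\rho_0$ is continuous, integrable and nonzero, and its Fourier transform does not vanish identically. Choose $\theta$ with $\int\rho_\theta\ne0$, and put $f=f_\theta$. Then
\[
T^{-1}\|I_Tf\|_{L^2}^2=\int_{-T}^T(1-|t|/T)\rho_\theta(t)\,dt\longrightarrow\int\rho_\theta ,
\]
and the limit is positive.

If $K$ existed, combining its bound with $|I_Tf|\le CT$ would give $\|I_Tf\|_{L^2}^2\le C_pT^{2-p+p(1/2-\eps)}$ for every $p<2$. This exponent is less than $1$ when $p$ is close to $2$, a contradiction.
\end{proof}

\subsection{Heisenberg examples}
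The examples below rest on the classical behaviour of theta sums near rational points; compare \cite{FJK77}.

\begin{proposition}\label{prop:heis}
On the standard Heisenberg nilmanifold the following hold.
\begin{enumerate}
\item There are a flow that is Diophantine of every type $\tau>1$, and a smooth zero-average $f$, such that $\limsup_{T\to\infty}|I_Tf(x)|/\sqrt{T\log T}=\infty$ on a set of positive measure.
\item For every $\tau>1$ there are a flow of type $\tau$ and a smooth zero-average $f$ such that $\limsup_{T\to\infty}T^{1/(\tau+1)}\|\A_Tf\|_\infty>0$.
\end{enumerate}
\end{proposition}

These examples lift to the standard filiform nilmanifold of any step $k\ge2$, where \eqref{trans} holds.

\begin{proof}
The suspension with roof $1$ of $(u,v)\mapsto(u+\alpha,v+u)$ on $\T^2$ is a Heisenberg nilflow with toral frequency $(\pm1,\alpha)$; see \cite[Section 2]{FF14}. Take $w\in C_c^\infty(0,1)$ with $\int w=1$, and define $f(\phi^t(u,v))=w(t)\e(v)$ for $0\le t<1$. For $x=\phi^t(u,v)$ and integer $T$,
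\[
|I_Tf(x)|=|W_T(u)|+O(1),\qquad W_T(u)=\sum_{0\le j<T}\e\Big(ju+\binom j2\alpha\Big).
\]

Suppose that $\gcd(p,q)=1$, $T=bq$ with $b$ a positive integer, and $|\alpha-p/q|\le1/(100T^2)$. Let $u_0$ satisfy $qu_0+p(q-1)/2\in\Z$. Then $\varphi(j)=\e(ju_0+\binom j2p/q)$ has period $q$. Expanding the square shows that the sum of $\varphi$ over a period has modulus $\sqrt q$. The same holds with $u_0$ replaced by any point of $u_0+q^{-1}\Z$. By completion, the incomplete sums of $\varphi$ are $O(\sqrt q\log2q)$.

If $|u-u_0|\le1/(100T)$, the terms of $W_T(u)$ are $\varphi(j)\e(\vartheta(j))$, where $\vartheta(0)=0$ and $\vartheta$ has total variation at most $1/50$ on $[0,T]$. Thus
\[
W_T(u)=\sum_{0\le r<q}\varphi(r)\omega(r),\qquad\omega(r)=\sum_{0\le i<b}\e(\vartheta(r+iq)).
\]
Here $|\omega(0)|\ge b/2$, and $\omega$ has total variation at most $1$. By partial summation,
\begin{equation}\label{gauss}
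|W_T(u)|\ge\tfrac14b\sqrt q=\tfrac14\sqrt{bT}\qquad\text{provided that }b\ge C\log2q .
\end{equation}
Let $a_n$ be the partial quotients of $\alpha$ and $p_n/q_n$ its convergents. The hypothesis on $\alpha$ holds with $q=q_n$, $b=b_n$ and $T_n=b_nq_n$ whenever $a_{n+1}\ge100b_n^2$.

For (1), take $b_n=\lceil n\log n\log\log n\rceil$ and $a_{n+1}=100b_n^2$ for large $n$. Then $\alpha$ has every type $\tau>1$. Also $\log T_n=O(n\log n)$, so $b_n/\log T_n\to\infty$. For large $n$, \eqref{gauss} holds on a set $E_n$ of $q_n$ equally spaced intervals of length $1/(50T_n)$. We have $|E_n|=1/(50b_n)$, so $\sum|E_n|=\infty$. For $n'>n$ we have $q_{n'}\ge100T_n$, and hence $|E_n\cap E_{n'}|\le2|E_n||E_{n'}|$. The Borel--Cantelli lemma for quasi-independent sets \cite{KS64} shows that $\limsup E_n$ has positive measure. This proves (1).

For (2), take $a_{n+1}=\lceil q_n^{\tau-1}\rceil$ and $b_n=\lfloor\sqrt{a_{n+1}}/10\rfloor$. Then $\alpha$ has type $\tau$, and $T_n$ is comparable to $q_n^{(\tau+1)/2}$. For large $n$, \eqref{gauss} gives $\sup_u|W_{T_n}(u)|\ge T_n/(4\sqrt{q_n})\ge cT_n^{1-1/(\tau+1)}$.
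\end{proof}

\end{document}
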